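\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\bb}{\mathbb}
\newcommand{\cl}{\mathcal}
\newcommand{\sC}{\mathsf C}
\newcommand{\ft}{\mathfrak t}
\newcommand{\E}{\mathbb E}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}

\title{\bf Spectral gap and Selberg's bound for covers of hyperbolic surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Let $X$ be a hyperbolic surface of finite area with $k\ge2$ cusps, other than the thrice-punctured sphere. For every large $N$ with $k(N-1)$ even, we construct a connected cover of $X$ of degree $N$, with $k$ cusps, whose new Laplace spectrum lies above
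\[
\tfrac14+N^{-2/3+\delta},\qquad \delta=10^{-5}.
\]
In particular, the modular group has subgroups of arbitrarily large finite index that satisfy Selberg's bound $\lambda_1\ge1/4$. The cover is built from a random regular graph whose edges are chosen one at a time, with a small bias.
\end{abstract}

\section{Introduction}

In this article we study the finite covers of a connected orientable hyperbolic surface $X=\Gamma\backslash\bb H$ of finite area with $k\geq1$ cusps. The spectrum of its Laplacian $\Delta$ consists of $[1/4,\infty)$ and finitely many eigenvalues in $[0,1/4)$. We write $\lambda_1(X)$ for the bottom of the nonzero spectrum. The \emph{new spectrum} of a cover is its spectrum on the orthogonal complement of the functions lifted from $X$.

The number $1/4$ is to surfaces what $2\sqrt{d-1}$ is to $d$-regular graphs, and for graphs the exact threshold is well understood. Ramanujan graphs were constructed by arithmetic methods in \cite{LPS,Mar}, and bipartite Ramanujan covers by interlacing in \cite{MSS,HPS}. Friedman \cite{Fri} proved that random regular graphs miss the threshold by at most $o(1)$. He \cite{He} showed that for $N^{2/3+o(1)}\le d\le N/2$ almost all $d$-regular graphs on $N$ vertices are Ramanujan, because their spectral edges lie inside the threshold by more than the Tracy--Widom scale. For fixed $d$, Huang, McKenzie and Yau \cite{HMY} proved edge universality, so that about $69\%$ of the graphs are Ramanujan. A deterministic construction in every degree was given recently in \cite{OAI}.

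For surfaces the question is older. Selberg \cite{Sel} conjectured in 1965 that $\lambda_1\ge1/4$ for all congruence subgroups of $\mathrm{PSL}_2(\bb Z)$, and proved $\lambda_1\ge3/16$. Kim and Sarnak \cite{KS} improved this to $975/4096$, and the conjecture has been verified for finitely many levels \cite{Hux,BLS}. Hide and Magee \cite{HM}, using the work of Bordenave and Collins \cite{BC} on random permutations, showed that a random cover of $X$ has no new spectrum below $1/4-o(1)$. Results of the same kind for closed surfaces are in \cite{LM,AM,MPH}, and a polynomial rate is in \cite{HMT}. All these asymptotic bounds stay below $1/4$. As noted in \cite{HP}, it was not known whether surfaces of arbitrarily large area can reach $1/4$ at all. Our main result gives such surfaces in the noncompact setting of Selberg's conjecture.

\begin{theorem}\label{main}
Let $X$ have $k\ge2$ cusps, and assume that it is not the thrice-punctured sphere. Let $\delta=10^{-5}$. For every sufficiently large $N$ with $k(N-1)$ even, $X$ has a connected cover of degree $N$ with exactly $k$ cusps whose new spectrum is contained in
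\[
\big(\tfrac14+N^{-2/3+\delta},\infty\big).
\]
\end{theorem}

By the Euler characteristic, the parity condition is necessary for any cover with $k$ cusps. The principal congruence subgroups $\Gamma(3)$ and $\Gamma(4)$ satisfy $\lambda_1\ge1/4$ \cite{Hux}. The first has index $12$ and four cusps. The second has six cusps and gives a cover of the thrice-punctured sphere $\Gamma(2)\backslash\bb H$. As Theorem \ref{main} can be iterated, we obtain the following.

\begin{corollary}\label{cor}
(i) For every large $N$, the group $\mathrm{PSL}_2(\bb Z)$ has a torsion-free subgroup of index $12N$, with four cusps, that satisfies $\lambda_1\ge1/4$.

(ii) Every hyperbolic surface of finite area with at least two cusps has an infinite tower of finite covers with no new spectrum below $1/4$.
\end{corollary}

We do not claim that these subgroups are congruence subgroups, so Selberg's conjecture itself is not affected. A surface with one cusp is covered by our results only after passing to a double cover. We also note that the bound $1/4$ with cusps is stronger than its closed analogue. Filling in the cusps preserves the Dirichlet energy and, by the Schwarz lemma, strictly decreases the hyperbolic area form. Thus the surfaces in (i) compactify to closed surfaces of genus $N-1$ with $\lambda_1>1/4$.

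Theorem \ref{main} rests on a statement about permutation matrices. Let $\bb F$ be the free group on a letter $\ft$ and a fixed nonempty finite set $\cl E_+$. A \emph{cusp function} is an even, continuous, $2\pi$-periodic function $f$ with $f(0)=0$ and
\[
f(\theta)\ge c/\log(4/|\theta|),\qquad |f'(\theta)|\le C/|\theta|\qquad(0<|\theta|\le\pi).
\]
We apply it to unitary operators as a function of $e^{i\theta}$. For a self-adjoint matrix $A$ over the group $C^*$-algebra, let $\mu_A$ be its spectral measure in the regular representation. Its total mass is the size of the matrix.

\begin{theorem}\label{perm}
Fix a cusp function $f$. There is $\varepsilon_0>0$ such that the following holds for large $N$ and $\log N\le D\le N^{\varepsilon_0}$. Let
\[
A=\sum_{w\in\cl S}b_w\otimes w+P_1\otimes f(\ft)+P_2\otimes f(\ft^2),\qquad \cl S\subset\bb F,
\]
be self-adjoint with real coefficients, where $P_1,P_2$ are orthogonal projections and $P_2=0$ if $N$ is even. Assume that the size of the matrices, $|\cl S|$, the lengths $|w|$ and the norms $\|b_w\|$ are at most $D$, and that
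\begin{equation}\label{edge}
\mu_A((-\infty,u])\le D\,u_+^{3/2}\qquad(u\in\bb R).
\end{equation}
Then $\bb F$ has an action on $N$ points, with $\ft$ an $N$-cycle, whose representation $\pi$ on the vectors of sum zero satisfies $\pi(A)\ge N^{-2/3+2\delta}$.
\end{theorem}

To prove Theorem \ref{perm} we pair half-edges one at a time, and follow the Green function of the graph in which each unpaired half-edge carries an infinite tree. Tree extensions are central in \cite{HY,HMY}. A pairing process with exact inverse updates, followed by biased switchings that improve the edge, is used for adjacency matrices in \cite{OAI}, which is the closest precedent for this part. Here the coefficients are matrices of growing size, and we have no explicit tree Green function and no irreducibility. We follow only three traces and one functional of the diagonal entries. To move the edge, we bias each new pair against the recent ones. This produces a drift that has a definite sign as a matrix.

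The cusps cause a separate difficulty. To resolve the scale $N^{-2/3}$ one must follow them to a height that is a power of $N$, where $\Delta$ involves words of polynomial length. Moreover, the cusp loops are never all part of a free basis of $\Gamma$, so they cannot all be prescribed independently. We therefore map $\Gamma$ to a free group in which every cusp is conjugate to a power of the single letter $\ft$, and we freeze $\ft$. Each cusp is then summed exactly into a cusp function. The map is obtained from high powers of Dehn twists, an idea used for closed surfaces in \cite{LM}; trees of long pants appear in \cite{BCP}. We show that the map moves the bottom of the spectrum by a negligible amount.

Our covers are not uniformly random, and we expect this to be essential. A uniform cover has about $k\log N$ cusps, and heuristically each new cusp acts as a critical rank-one perturbation of the spectral edge. This suggests a behavior unlike that of regular graphs.

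\begin{conjecture}
With probability tending to one, a uniformly random cover of $X$ of degree $N$ has a new eigenvalue below $1/4$.
\end{conjecture}

Section \ref{s2} studies the Green function on $\bb F$. Section \ref{s3} defines the pairing process, and Section \ref{s4} derives its self-consistent equations. Theorem \ref{perm} is proved in Section \ref{s5}, and Theorem \ref{main} in Section \ref{s6}.

\subsection*{Conventions}
We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for Schatten norms, and $|\cdot|$ for the Euclidean or Hilbert--Schmidt norm. Inequalities between symmetric matrices are in the sense of quadratic forms. The symbol $\sC$ denotes a quantity bounded by an absolute power of $D$. Fix a small $\varepsilon>0$ and put
\[
K=N^\varepsilon,\qquad \varepsilon_0=\varepsilon e^{-1/\varepsilon}.
\]
In Sections \ref{s3}--\ref{s5}, both $a\ls b$ and $a=O(b)$ mean $\|a\|\le K^Cb$, with $C$ independent of $\varepsilon$. We take $\varepsilon$ so small that every $\sC$ that occurs is at most $K^{1/10}$, and every such $K^C$ is at most $N^{\delta/10}$.

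\section{Green function on the free group}\label{s2}

\subsection{Linearization}
We use a positive version of the linearization trick \cite{HT}. Suppose that, in every orthogonal representation, a block matrix $H$ has norm at most $\sC$, a diagonal block $H_{22}\ge1/\sC$, and Schur complement $A$. Then $H$ is congruent to $A\oplus H_{22}$ by a map of condition number at most $\sC$. By min--max, \eqref{edge} passes to $H$ with the constant $\sC$. Also, $\pi(H)\ge\kappa>0$ implies $\pi(A)\ge\kappa$.

For a word $w=w_1\cdots w_l$ we have
\[
2\langle v,(b_w\otimes w)v\rangle=-|b_w^*v|^2-|v|^2+\min_{v_1,\dots,v_{l-1}}l\sum_{n=1}^l|v_{n-1}-w_nv_n|^2,\qquad v_0=-b_w^*v,\quad v_l=v.
\]
The form in the auxiliary variables is at least $1/l$. So we may replace $A$ by
\[
H=a_0(\ft)+\sum_{e\in\cl E}a_e\otimes e,\qquad a_0(\theta)=a+a'e^{i\theta}+a'^*e^{-i\theta}+f(\theta)P_1+f(2\theta)P_2 .
\]
Here $\cl E=\cl E_+\cup\cl E_+^{-1}$, $\bar e=e^{-1}$ and $a_{\bar e}=a_e^*$. The coefficients act on a real space $\cl K$ of dimension at most $\sC$.

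Finally, replace $f$ by $f_*=\max(f,c_0/\log N)$, with $c_0$ so small that $f_*=f$ at all nontrivial $N$th roots of unity. This increases $H$, so it preserves \eqref{edge}. It does not change $\pi(H)$ when $\ft$ is an $N$-cycle.

\subsection{Self-energies}
Let $0<\kappa\le4$, and consider $(H+\kappa)^{-1}$ on $\cl K\otimes\ell^2(\bb F)$. Denote its diagonal block by $g$, and the symbol of its compression to $\ell^2(\langle\ft\rangle)$ by $G(\theta)$. Then $g=\int G$, where $\int$ is the mean over $\theta$.

For $e\in\cl E$, the edge $\{1,e^{-1}\}$ is a bridge for $H$. Restrict $H+\kappa$ to the side containing $e^{-1}$, and let $g^{(e)}$ be the diagonal block at $e^{-1}$ of the inverse. Put $\Sigma_e=a_eg^{(e)}a_e^*$. It decreases when $H+\kappa$ increases. Schur's formula gives
\begin{equation}\label{schur}
G(\theta)^{-1}=a_0(\theta)+\kappa-\sum_e\Sigma_e,\qquad g^{(e)}=(g^{-1}+\Sigma_{\bar e})^{-1}.
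\end{equation}
Applied to the two ends of a bridge, it also gives
\begin{equation}\label{VJ}
(1+\cl V)^{-1}=1+J>0,\qquad \cl V=g^{1/2}\begin{pmatrix}\Sigma_e&a_e\\a_e^*&\Sigma_{\bar e}\end{pmatrix}g^{1/2},\qquad J=\begin{pmatrix}0&J_e\\J_e^*&0\end{pmatrix}.
\end{equation}
This defines $J_e=J_{\bar e}^*$, and shows that $\|J_e\|<1$. The next lemma shows that the cusps create no resonance.

\begin{lemma}\label{lemG}
We have $1/\sC\le G(\theta)\le\sC$. For $\kappa\le\kappa'\le4$ we have $0\le g(\kappa)-g(\kappa')\le\sC(\sqrt{\kappa'}-\sqrt\kappa)$.
\end{lemma}

\begin{proof}
The lower bound follows from $\|H\|\le\sC$. The last claim follows from $\int(u+\kappa)^{-2}d\mu_H\le\sC\kappa^{-1/2}$.

Let $\lambda(\theta)$ be the least eigenvalue of $G(\theta)^{-1}$. Conditional expectations contract $L^{5/4}$, so
\begin{equation}\label{54}
\int\lambda(\theta)^{-5/4}\le\int(u+\kappa)^{-5/4}d\mu_H(u)\le\sC .
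\end{equation}
Write $G(\theta)^{-1}=A_0(\theta)+f_*(\theta)P_1+f_*(2\theta)P_2$, where $A_0$ is $\sC$-Lipschitz. The self-energies defined with $f$ are at least those defined with $f_*$. Hence \eqref{schur} for $f$, at $\theta=0$, gives $A_0(0)\ge0$.

Let $|\theta|\le\pi/2$, and let $v$ be a unit eigenvector for $\lambda(\theta)$. As $f_*\ge1/\sC$, we get $\langle v,P_jv\rangle\le\sC(\lambda(\theta)+|\theta|)$. Moreover $|\theta|\,|f_*(j\theta)-f_*(j\theta')|\le C|\theta-\theta'|$. Testing with $v$ therefore gives
\[
\lambda(\theta')\le\sC\big(\lambda(\theta)+|\theta-\theta'|\big)\qquad(|\theta-\theta'|\le1/2).
\]
For $|\theta-\pi|\le\pi/2$ the same argument applies at the point $\pi$, with $A_0+fP_1$ in place of $A_0$. If $\lambda(\theta)\le1/2$, we restrict \eqref{54} to $|\theta'-\theta|\le\lambda(\theta)$ and obtain $\lambda(\theta)^{-1/4}\le\sC$.
\end{proof}

Let $\cl B$ be the space of symmetric block-diagonal matrices $b=(b_e)$ on $\cl K^{\cl E}$, with the inner product $\tr(bb')$. Define
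\[
B(\theta)_{ee'}=g^{-1/2}G(\theta)g^{-1/2}-\delta_{ee'},\qquad \Psi_1(b)_e=\int(BbB)_{ee},\qquad(\cl Jb)_e=J_eb_{\bar e}J_e^* .
\]
The maps $\Psi_1$ and $\cl J$ are self-adjoint and preserve positivity. The norm of a positivity preserving map is attained at $b=1$.

\begin{lemma}\label{lemPsi}
For $\kappa,s\in(0,1]$, the map $\Psi_s=s\sum_{l\ge0}(1-s)^l(\Psi_1\cl J)^l\Psi_1$ satisfies $\|\Psi_s\|\le\sC s/(s+\sqrt\kappa)$.
\end{lemma}

\begin{proof}
Let primes refer to some $\kappa'>\kappa$. We change basis in both models so that $g=1$. Put
\[
x_e=\Sigma_e-\Sigma_e',\qquad y_e=g'^{-1}+\Sigma'_e-1-\Sigma_e,\qquad Z=G'(\theta)^{-1}-G(\theta)^{-1}.
\]
By monotonicity $x_e,y_e\ge0$, and $x_e+y_e=g'^{-1}-1$. The matrix $Z$ is independent of $\theta$, and $Z\ge(\kappa'-\kappa)/\sC+\sum_ex_e$. By Lemma \ref{lemG} there is $\alpha=\sC(\sqrt{\kappa'}-\sqrt\kappa)$ such that $y\le\alpha$ and $Z\le\alpha G(\theta)^{-1}$. Choose $\kappa'$ so that $\alpha=s/2$.

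Since $J_e=-a_e(1+\Sigma_{\bar e})^{-1}$, the second relation of \eqref{schur} gives $x\ge(1-\alpha)\cl Jy$. Next, $\langle u,g'^{-1}u\rangle$ is the minimum of $\int\langle v,(G^{-1}+Z)v\rangle$ subject to $\int v=u$. For $v=Gu+w$ with $\int w=0$, this integral equals
\[
|u|^2+\langle u,Zu\rangle+\int\langle w,G^{-1}w\rangle+\int\big|Z^{1/2}((G-1)u+w)\big|^2 .
\]
Hence $g'^{-1}-1\ge Z+(1-\alpha)\int(G-1)Z(G-1)$. Since
\[
\Psi_1(x)_e=\sum_{e'\ne e}x_{e'}+\sum_{e'}\int(G-1)x_{e'}(G-1),
\]
we conclude that $y\ge(\kappa'-\kappa)/\sC+(1-s)\Psi_1\cl Jy$. Iteration gives
\[
\sum_l(1-s)^l(\Psi_1\cl J)^l(1)\le\frac{\sC\alpha}{\kappa'-\kappa}\le\frac{\sC}{s+\sqrt\kappa}.\qedhere
\]
\end{proof}

\section{Local pairings}\label{s3}

Fix the parameters
\[
R=N^\delta,\quad L=R^{14},\quad\tau=L^{-8},\quad\beta_*=\tau^{-2},\quad\sigma=RN^{-1/3},\quad s_*=\beta_*^{10}N^{-1/3}.
\]
We use Section \ref{s2} at the two values $\kappa_0=\sigma^2$ and $\kappa_1=(Ls_*)^2$. From now on $\cl K,g,\cl V,J,B$ are the direct sums of the two versions, and $\cl B,\cl J,\Psi_s$ are defined from these sums. The second summand is needed only in Lemma \ref{lemP}. By Lemma \ref{lemPsi}, $\|\Psi_s\|\le\sC s/(s+\sigma)$.

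\subsection{One pairing}
Let $\ft$ act on $[N]$ by the cyclic shift. A \emph{site} of type $e$ is a pair $(e,n)\in\cl E\times[N]$. To pair $(e,n)$ with $(\bar e,n')$ is to declare that $e$ maps $n'$ to $n$. Let $m_e+1$ be the number of unpaired sites of type $e$. Let $V_e\subset\bb R^N$ be the space of vectors of sum zero supported on them, and put $\cl H=\bigoplus_e\cl K\otimes V_e$.

Operators on $\cl H$ are extended by zero when necessary, and $b\in\cl B$ acts as $\bigoplus_e b_e\otimes1$. We write $\Tr_V$ for the partial traces of the diagonal blocks, so that $\tr(b\Tr_VZ)=\Tr(bZ)$.

For an unpaired site $x=(e,n)$, let $u_x$ be the normalized projection of the $n$th basis vector to $V_e$. Put $\iota_x=1\otimes u_x:\cl K\to\cl H$. The average of $u_x$ over the unpaired sites of type $e$ is $0$, and that of $u_xu_x^*$ is $1/m_e$ on $V_e$. Over a complete pairing, the successive vectors $u_i$ and $u_j$ of types $e$ and $\bar e$ form two orthonormal bases, and $\pi(e)=\sum u_iu_j^*$.

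A \emph{state} consists of a partial pairing, a positive definite operator $M$ on a Euclidean space, and a linear map $E$ from that space to $\cl H$. We put
\[
W=EM^{-1}E^*-1\ge-1 .
\]
Initially $Ev=(g^{-1/2}v)_{e\in\cl E}$, and $M$ is the direct sum of $\pi(G_{\kappa_0}^{-1})-2\kappa_0$ and $\pi(G_{\kappa_1}^{-1})$. It is positive by Lemma \ref{lemG}. When sites $i,j$ of types $e,\bar e$ are paired, we put $\iota=(\iota_i,\iota_j)$ and $\Pi=1-\iota\iota^*$, and we update
\[
M'=M+E^*\iota\cl V\iota^*E,\qquad E'=\Pi E .
\]
By \eqref{schur}, the first summand of $M$ equals $\pi(H)-\kappa_0$ at a complete pairing. \emph{So Theorem \ref{perm} follows if the pairing can be completed with $M>0$.}

We may also add any positive semidefinite operator $Z$ to $W$, by passing to $M\oplus1$ and $(E,Z^{1/2})$. This is harmless, because the final matrix then contains the original final matrix as a principal block.

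Write $\omega_x=\iota_x^*W\iota_x$, $r_x=|W\iota_x|^2$ and $\omega=\iota^*W\iota$. The indices $1,2$ refer to the sites $i,j$, so $\omega$ has diagonal blocks $\omega_1,\omega_2$. We call the pair \emph{acceptable} if
\[
\xi:=|\omega_{12}|+|\omega_1||\omega_2|\le1/4 .
\]

\begin{lemma}\label{lemT}
If $J\omega$ has spectral radius less than $1$, then $M'>0$ and
\begin{equation}\label{update}
W'=\Pi(W+W\iota T\iota^*W)\Pi,\qquad T=(1-J\omega)^{-1}J .
\end{equation}
This applies to every acceptable pair, and then, with absolute constants,
\begin{equation}\label{T}
T_{12}=J_e+O(\xi),\qquad T_{11}=J_e\omega_2J_e^*+O(\xi|\omega_2|),\qquad T_{22}=J_e^*\omega_1J_e+O(\xi|\omega_1|).
\end{equation}
For the other pairs we set $T=0$, and \eqref{T} remains true.
\end{lemma}

\begin{proof}
By \eqref{VJ}, $1+\cl V(1+u\omega)=(1+J)^{-1}(1-uJ\omega)$. Hence $1+(1+u\omega)^{1/2}\cl V(1+u\omega)^{1/2}$ is invertible for $0\le u\le1$. It is positive at $u=0$, and its positivity at $u=1$ is equivalent to $M'>0$. Woodbury's formula gives \eqref{update}.

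For an acceptable pair, the Neumann series of $J\omega$ is dominated blockwise by that of the scalar matrix $\left(\begin{smallmatrix}|\omega_{12}|&|\omega_2|\\|\omega_1|&|\omega_{12}|\end{smallmatrix}\right)$. This matrix has spectral radius at most $3/4$, and summing its series gives \eqref{T}.
\end{proof}

\subsection{The random process}
We run the process for times $t$ with $s=e^{-t}\in[N^{-3/5},1]$. Put
\[
m=Ns,\qquad v=\frac s{s+\sigma},\qquad\Lambda=N^{1/3}v,\qquad\varrho=\frac{N^{-1/3}}{s+\sigma},\qquad d=\frac{\beta\Lambda}m,\qquad\eta=\beta^3\varrho^{1/2}.
\]
Here $\beta=\beta_*$ up to the time $t_*+\tau$, where $e^{-t_*}=s_*$, and $\beta=1$ afterwards. We shall often use
\begin{equation}\label{scales}
\Lambda^2=mv\varrho,\qquad\Lambda^{-1}\le4\varrho,\qquad\Lambda d\le\beta\varrho,\qquad md^2\le\beta^2\varrho,\qquad\eta\le R^{-1/2}.
\end{equation}
Up to the time $t_*+\tau$ we even have $\eta\le2\beta_*^{-2}$.

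For each $e\in\cl E_+$, pairs are proposed at rate $m_e$, and the acceptable ones are carried out. Let $\E$ denote the average over independent uniform unpaired sites $i,j$ of types $e,\bar e$. The proposal has density $1+\varphi$ with respect to $\E$, where $\varphi=m_eu_i^*y_eu_j$ and $y_e$ is an adapted $N\times N$ matrix. This \emph{bias} is \emph{admissible} if
\[
\|y_e\|\le d,\qquad|\varphi|\le\beta^2\varrho^{1/2}.
\]
The function $\varphi$ has mean zero in each variable, and for functions $h,h'$ of one site
\begin{equation}\label{bias}
|\E\,\varphi\,h(i)h'(j)|\le d\,(\E h^2)^{1/2}(\E h'^2)^{1/2}.
\end{equation}
Let $Y$ be the symmetric operator with blocks $Y_{e\bar e}=J_e\otimes y_e$ for $e\in\cl E_+$. For a function $h$ of the state, with increment $\mathrm Dh$ (zero on rejection), the drift and the variance rate are
\[
\cl Lh=\sum_{e\in\cl E_+}m_e\E(1+\varphi)\mathrm Dh,\qquad\cl Qh=\sum_{e\in\cl E_+}m_e\E(1+\varphi)(\mathrm Dh)^2 .
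\]

We follow the traces $\cl T_k(b)=\Tr(Wb)^k$ for $b\in\cl B$, through the quantities
\[
S=\Tr_VW,\qquad h_2(b)=\cl T_2(b)-m\tr(b\Psi_sb),\qquad h_3(b)=\cl T_3(b).
\]
We also follow $\cl D\in\cl B$, where $\cl D_e$ is the sum of $F(\omega_x)$ over the unpaired sites of type $e$, and
\[
F(Z)=w(Z)Z^2,\qquad w(Z)=\Big(1+\frac{\log(1+|Z|^2)}{\varepsilon_0\log N}\Big)^{\log K}.
\]
The weight has two useful properties. First, $w(Z)\ge N$ if $|Z|\ge K$. Second, $w(Z')\ls w(Z)$ if $|Z'|\le\sC(2+|Z|)^C$ with $C$ absolute. We call the state \emph{good} if
\begin{equation}\label{good}
|m_e-m|\le K\sqrt m,\quad\|S\|\le\beta\Lambda,\quad|h_2(b)|\le\Lambda^2\|b\|^2,\quad|h_3(b)|\le K\Lambda^3\|b\|^3,\quad\tr\cl D\le\beta\Lambda .
\end{equation}

\begin{lemma}\label{basic}
Let $\Av$ be the average over the unpaired sites. In a good state we have $|\omega_x|\le K$ and
\begin{gather*}
\|W\|_2^2\ls mv,\qquad\|W\|\le\|W\|_3\ls\Lambda,\qquad|\iota_x^*W\iota_y|\ls1,\qquad\E\xi^2\ls1/m,\\
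r_x\ls\Lambda,\qquad\Av r_x\ls1,\qquad\Av r_x^2\ls\Lambda^2d,\qquad\Av|\omega_x|^2\ls d .
\end{gather*}
\end{lemma}

\begin{proof}
The bounds on $\omega_x$ come from $\cl D$, and the bound on the other entries from $1+W\ge0$. The same positivity gives $\|W\|_3^3\le\Tr W^3+2\Tr W^2$ and $\iota_x^*(W^2)^{1/2}\iota_x\le\omega_x+2$. The latter implies $r_x\ls\|W\|$ and, by Cauchy--Schwarz, $\sum_xr_x^2\ls\|W\|_3^3$. The bound on $\xi$ follows from
\begin{equation}\label{off}
\E|\iota_i^*Z\iota_j|^2\le\|Z\|_2^2/m_e^2,
\end{equation}
which holds for every $Z$.
\end{proof}

At time $0$ we have $W=\pi(B)+Z$, where $Z$ is circulant and $\|Z\|\le\sC\kappa_0$. Outside a set of measure $C/N$, the symbol $B$ has total variation at most $\sC$. Its Riemann sums therefore have errors at most $\sC/N$. Since $\int B_{ee}=0$, the initial state satisfies, for $\|b\|\le1$,
\begin{equation}\label{initial}
|\omega_x|\le\sC\kappa_0,\qquad\|S\|+|h_2(b)|\le\sC R^2N^{1/3},\qquad|h_3(b)|\le\sC N,\qquad\tr\cl D\ls1 .
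\end{equation}

\section{Self-consistent equations near the edge}\label{s4}

Throughout this section the state is good, the bias is admissible, and $\|b\|\le1$.

\subsection{The traces}

\begin{proposition}\label{traces}
Let $S_l=\Tr_V(W(bW)^{l-1})$. For $k=1,2,3$ we have $\cl Q\cl T_k\ls\eta^2\Lambda^{2k}$ and
\[
\cl L\cl T_k=-k\cl T_k+\frac k{2m}\sum_{l=1}^{k+1}\tr(S_l\,\cl JS_{k+2-l})+k\Tr\big(YW(bW)^k\big)+O(\eta\Lambda^k).
\]
\end{proposition}

\begin{proof}
For $1\le l\le4$ put
\[
\alpha_l=\Lambda^{1-l}\iota^*W(bW)^{l-1}\iota,\qquad\tilde\alpha_l=\Lambda^{1-l}\iota^*W(\Pi bW)^{l-1}\iota .
\]
Their diagonal blocks are $O(\mathsf a_n)$, where $\mathsf a_n=|\omega_n|+r_n/\Lambda$ for $n=1,2$. Define
\[
\zeta=\sum_{l=2}^4|(\alpha_l)_{12}|+\mathsf a_1\mathsf a_2+(\mathsf a_1+\mathsf a_2+\xi)/\Lambda .
\]
By Lemma \ref{basic}, \eqref{off} and \eqref{scales}, we have $\zeta,\xi\ls1$, $\E\mathsf a_n^2\ls d$ and $m\E\zeta^2\ls\beta^2\varrho$. Call a term \emph{negligible} if it is $O(\zeta(\zeta+\xi))$. The mean of its absolute value is then $O(\eta/m)$.

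We first remove the two sites. Expanding $\Pi=1-\iota\iota^*$, which commutes with $b$, we get
\[
\Lambda^{-k}\big(\Tr(\Pi W\Pi b)^k-\Tr(Wb)^k\big)=-k\Lambda^{-1}\tr(\alpha_kb)+O(\zeta^2).
\]
In the same way, $\tilde\alpha_l-\alpha_l$ is a sum of products of $b$'s and at least two $\alpha$'s, with coefficients $O(1/\Lambda)$. Hence $(\tilde\alpha_l-\alpha_l)_{12}$, $\mathsf a_2(\tilde\alpha_l-\alpha_l)_{11}$ and $\mathsf a_1(\tilde\alpha_l-\alpha_l)_{22}$ are negligible.

Next, \eqref{update} gives
\[
\Lambda^{-k}\big(\Tr(W'b)^k-\Tr(\Pi W\Pi b)^k\big)=\sum_{p=1}^k\frac kp\sum_{\substack{l_1+\dots+l_p=k+p\\ l_1,\dots,l_p\ge2}}\tr(T\tilde\alpha_{l_1}\cdots T\tilde\alpha_{l_p}).
\]
By \eqref{T}, the diagonal blocks of $T\tilde\alpha_l$ are $O(\zeta)$, and its off-diagonal blocks are $O(\mathsf a_2)$ and $O(\mathsf a_1)$. So the term $p=3$ is negligible, and for $p=2$ only the off-diagonal blocks matter. Inserting \eqref{T}, we find that up to negligible terms
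\begin{equation}\label{incr}
\Lambda^{-k}\mathrm D\cl T_k=-k\Lambda^{-1}\tr(\alpha_kb)+k\tr(J\alpha_{k+1})+k\sum_{l=1}^{k+1}\tr\big((\alpha_l)_{11}J_e(\alpha_{k+2-l})_{22}J_e^*\big).
\end{equation}
The right side is $O(\zeta)$. This gives the bound on $\cl Q\cl T_k$. It also shows that \eqref{incr} holds on rejection, where $\xi>1/4$.

We now average \eqref{incr}. The first term gives $-k\cl T_k$, with or without bias. The second has mean zero under $\E$, and the bias turns it into the term with $Y$. The third factorizes by independence, and by \eqref{bias} the bias changes its contribution by $O(md^2\Lambda^k)$. Finally,
\begin{equation}\label{Sl}
S_1\ls\beta\Lambda,\qquad S_2=m\Psi_sb+O(\Lambda^2)\ls mv,\qquad S_l\ls\Lambda^l\quad(l=3,4).
\end{equation}
So replacing $m_e$ by $m$ costs $O(\eta\Lambda^k)$. For $k=2$ this uses $\sqrt m\,v^2\le\Lambda\varrho^{-1/2}\le4\varrho^{1/2}\Lambda^2$.
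\end{proof}

We also need a cruder bound for a general test matrix.

\begin{lemma}\label{crude}
Let $Z$ be symmetric with $\|Z\|\le1$, and let $h=\Tr(bWZW)$. Then $\cl Lh\ls m$ and $\cl Qh\ls\varrho m^2$.
\end{lemma}

\begin{proof}
We have $\mathrm Dh=2\Tr(b\,\mathrm DW\,ZW)+O(\|\mathrm DW\|_2^2)$, and on acceptance
\[
\mathrm DW=W\iota T\iota^*W-W\iota(1+T\omega)\iota^*-\iota(1+\omega T)\iota^*W+\iota(\omega+\omega T\omega)\iota^* .
\]
Apart from $2\Lambda^2\tr(T\alpha)$, where $\alpha=\Lambda^{-2}\iota^*WZWbW\iota$, all terms of $\mathrm Dh$ are therefore
\[
O\big(r_1r_2+|\omega_2|^2r_1^2+|\omega_1|^2r_2^2+r_1+r_2+|WZ\iota|^2\big).
\]
This quantity is $O(\Lambda^2)$ and has mean $O(1)$.

The diagonal blocks of $\alpha$ are $O(\mathsf a_n)$. Like those of $\omega$, they have means $O(d)$. The off-diagonal blocks of $\alpha$ have second moments $O(d^2)$, and means $O(d^2)$ under the biased law. By \eqref{T} and \eqref{bias}, the mean and the second moment of $\tr(T\alpha)$ are thus $O(1/m)$. The claim follows from $\Lambda^2\le\varrho m$.
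\end{proof}

\subsection{The diagonal entries}

\begin{proposition}\label{diag}
We have $\cl L\cl D\le(\Psi_s\cl J-1)\cl D+O(\eta\Lambda)$.
\end{proposition}

\begin{proof}
For an unpaired site $x$ put $a=(a_1,a_2)=\iota_x^*W\iota$ and $Z=aTa^*$. Let $w_x=w(\omega_x)$ and $\bar w=w_x+w_1+w_2$. Since $1+W\ge0$, and $\langle u_x,u_y\rangle=-1/m_e$ for distinct sites of type $e$, we have
\begin{equation}\label{contr}
\|a_n\|\le1+|\omega_x|+|\omega_n|+2/m .
\end{equation}
At all points used below, the second and third derivatives of $F$ are therefore $O(\bar w)$. Also $F(0)=0$ and $F'(0)=0$.

Write $[h]=m\sum_x\E\,\bar wh$, and define
\begin{gather*}
\mathsf p=|a_1||\omega_2|+|a_2||\omega_1|,\\
\mathsf n=|a_1||a_2|+|a||\omega_1||\omega_2|+(|\omega_x|+|\omega_{12}|+1/m)\,\mathsf p .
\end{gather*}
We have $w_x\ls1+\tr F(\omega_x)$ and $\Av\tr F(\omega_x)\ls d$. Moreover $\E|a_n|^2\ls r_x/m$ and $\sum_x|a_n|^2\ls r_n$. With Lemma \ref{basic} and the independence of $i$ and $j$, these give
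\begin{equation}\label{brackets}
[\,|a|^2]\ls m,\qquad[\,|\omega_x|^2]\ls m^2d,\qquad[\mathsf p^2]\ls md,\qquad[\mathsf n^2]\ls md\cdot\Lambda d .
\end{equation}

(i) We first reduce to the increments $F(\omega_x+Z)-F(\omega_x)$. If $x$ stays unpaired, its new vector is the normalization of $\Pi u_x$. Hence $\omega_x'=\omega_x+Z+O(|a|/m+m^{-2})$. By \eqref{brackets}, the error changes the drift by $O(\sqrt{md})$.

If $x\in\{i,j\}$, then $Z=O(\xi)$. So the true increment, on acceptance or rejection, differs from
\[
\big(F(\omega_x+Z)-F(\omega_x)\big)-F(\omega_x)
\]
by $O(\bar w\xi(\xi+|\omega_x|))$. As $\E(w_1+w_2)\xi^2\ls1/m$, this also contributes $O(\sqrt{md})$. The terms $-F(\omega_i)-F(\omega_j)$ contribute exactly $-\cl D$.

(ii) Consider the linear term $F'(\omega_x)Z$. By \eqref{T} and \eqref{bias},
\[
\E(1+\varphi)Z\ls\frac{r_x}m\big(d+m^{-1/2}\big)+d\Big(\frac{r_xd}m\Big)^{1/2}.
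\]
Here we used $\E\omega_n=O(d)$, and that the average of $\xi|\omega_2|$ over $j$ is $O(d)$ for each fixed $i$. We have $F'(\omega_x)=O(w_x|\omega_x|)$, with $\Av w_x|\omega_x|r_x\ls\Lambda d$ and $\Av w_x|\omega_x|\sqrt{r_x}\ls\sqrt d$. So the linear terms contribute
\[
O\big(md\,(\Lambda d+\Lambda m^{-1/2}+\sqrt m\,d)\big)=O(\eta\Lambda).
\]

(iii) Put $Z_1=a_1J_e\omega_2J_e^*a_1^*$ and $Z_2=a_2J_e^*\omega_1J_ea_2^*$. Then $Z=Z_1+Z_2+O(\mathsf n)$, $Z_n=O(\mathsf p)$ and $|Z_1||Z_2|\ls\mathsf n^2$. Taylor's formula gives
\begin{align*}
F(\omega_x+Z)-F(\omega_x)-F'(\omega_x)Z&=F(Z)+O(\bar w|\omega_x||Z|^2)\\
&=F(Z_1)+F(Z_2)+O\big(\bar w\mathsf n(\mathsf n+\mathsf p)\big).
\end{align*}
For a contraction $c$ we have $F(c\omega_2c^*)\le cF(\omega_2)c^*$. Dividing $a_1$ by the right side of \eqref{contr} changes $Z_1$ by $O(\mathsf n)$. Therefore
\[
F(Z_1)\le a_1J_eF(\omega_2)J_e^*a_1^*+O\big(\bar w\mathsf n(\mathsf n+\mathsf p)\big),
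\]
and likewise for $Z_2$. By \eqref{brackets}, the errors contribute $O(md\sqrt{\Lambda d})$. The main terms contribute $m^{-1}\Tr_V(W(\cl J\cl D)W)$, up to $O(md(\max|\varphi|+m^{-1/2}))$. We conclude by \eqref{Sl}.
\end{proof}

\subsection{Stability}
For $t'\le t$, with corresponding values $s'\ge s$ and $\Lambda'$, define
\[
\cl U_{t,t'}=\frac s{s'}+\Big(1-\frac s{s'}\Big)\cl J\Psi_s=\frac s{s'}\big(1-(1-s')\cl J\Psi_1\big)\big(1-(1-s)\cl J\Psi_1\big)^{-1}.
\]
This map preserves positivity. Differentiation and Lemma \ref{lemPsi} give
\begin{equation}\label{U}
\partial_t\Psi_s=-\Psi_s+\Psi_s\cl J\Psi_s,\qquad\partial_{t'}\cl U_{t,t'}=(1-\cl J\Psi_{s'})\,\cl U_{t,t'},\qquad\|\cl U_{t,t'}\|\le\sC\Lambda/\Lambda'.
\end{equation}
From now on we stop the process when the state ceases to be good or the bias ceases to be admissible. All estimates are meant up to and including the stopping time.

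\begin{proposition}\label{stab}
Let $\beta$ be constant on $[t_0,t_1]$, and let $\eta$ take its value at $t_1$. With probability $1-o(1)$, the following hold for all $t\in[t_0,t_1]$:
\begin{align*}
S(t)&=\cl U_{t,t_0}^*S(t_0)+\int_{t_0}^t\cl U_{t,t'}^*\Tr_V(WYW)\,dt'+O(\eta\Lambda),\\
h_k(t;b)&=h_k(t_0;\cl U_{t,t_0}b)+O(\eta\Lambda^k)\qquad(k=2,3),\\
\tr\cl D(t)/\Lambda(t)&\ls\tr\cl D(t_0)/\Lambda(t_0)+\eta .
\end{align*}
Moreover, with probability $1-o(1)$ we have $|m_e-m|\le K\sqrt m/2$ at all times.
\end{proposition}

\begin{proof}
Put $h_1=\cl T_1$, and regard $h_k$ as a homogeneous polynomial on $\cl B$. By Proposition \ref{traces}, \eqref{Sl} and \eqref{U}, the drift of $h_k(b)$ is its derivative in the direction $(\cl J\Psi_s-1)b$, up to $O(\eta\Lambda^k)$. For $k=1$ there is the additional term $\Tr(bWYW)$. For $k=2,3$ the corresponding term is $O(d\Lambda^{k+1})$ and is absorbed. By \eqref{U}, the linear drift cancels in $t'\mapsto h_k(t';\cl U_{t,t'}b)$.

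Let $\cl M$ be the martingale part of $h_k$. By Doob's inequality, all coefficients of $\int\Lambda^{-k}d\cl M$ are $O(\eta)$, uniformly in time, with probability $1-o(1)$. Integration by parts, with \eqref{U}, now gives the first two claims for all $t$ simultaneously.

By Proposition \ref{diag}, the nonnegative process $t'\mapsto\tr(\cl D(t')\,\cl U_{t,t'}1)$ has drift at most $O(\eta\Lambda(t))$. It dominates $e^{-1}\tr\cl D(t')$ when $t-t'\le1$. The maximal inequality for nonnegative supermartingales, used for at most $\log N$ values of $t$, gives the third claim.

Finally, a proposal is rejected with probability $O(\E\xi^2)=O(1/m)$. So $e^tm_e$ has drift $O(e^t)$ and variance rate at most $2me^{2t}$. We apply Doob's inequality up to each integer time.
\end{proof}

\section{Moving the edge}\label{s5}

\subsection{The state at time $t_*$}
We use no bias up to the time $t_*$. By \eqref{initial} and Proposition \ref{stab}, with probability $1-o(1)$ the process is not stopped, and
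\[
\|S(t_*)\|\ls R^2\Lambda,\qquad S(t_*)\le\sC R^2N^{1/3}\,\Psi_{s_*}(1)+O(\Lambda/R).
\]
This positive part of $S$ comes from the shift $-2\kappa_0$ in the initial state. It is too large for \eqref{good} with $\beta=1$, and we have to cancel it. Put
\[
\Xi=\Psi_{s_*}\cl J\Psi_{s_*}(1)=s_*^2\sum_{l\ge1}l(1-s_*)^{l-1}(\Psi_1\cl J)^l\Psi_1(1)\ge0 .
\]
In the series for $\Psi_{s_*}(1)$, the terms with $l\ge1/(R^3s_*)$ are dominated by $R^3\Xi$. The others sum to at most $\sC R^{-3}$, by Lemma \ref{lemPsi} at $s=R^3s_*$. Thus
\begin{equation}\label{planted}
S(t_*)\le\sC R^5N^{1/3}\,\Xi+O(\Lambda/R).
\end{equation}
On $[t_*,t_*+\tau]$ we have, up to absolute constants,
\[
v\asymp1,\qquad\Lambda\asymp N^{1/3},\qquad\varrho\asymp\beta^{-10},\qquad s\asymp(\Lambda\varrho)^{-1},\qquad m\asymp\Lambda^2/\varrho .
\]
The next lemma says that $W$ is essentially carried by a small delocalized subspace.

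\begin{lemma}\label{lemP}
At time $t_*$ there are orthogonal projections $P_e$ of $\bb R^N$ such that, with $P=\bigoplus_e1\otimes P_e$,
\[
\Tr P\ls ms^2L^4,\qquad\|W(1-P)\|_2^2\ls m/L,\qquad|P_eu|^2\ls L^3\varrho^{1/2}\Lambda^{-1}\|u\|_{\ell^1}^2\quad(u\in\bb R^N).
\]
\end{lemma}

\begin{proof}
Write $W=W^{(0)}\oplus W^{(1)}$, and similarly for $M$. The self-energies decrease with $\kappa$, so $M^{(0)}\le M^{(1)}$ for every partial pairing. With $c=g(\kappa_0)^{-1/2}g(\kappa_1)^{1/2}$, this gives
\[
Z:=1-cc^*+W^{(0)}-cW^{(1)}c^*\ge0 .
\]
Lemma \ref{lemG} gives $0\le1-cc^*\le\sC Ls$. Lemma \ref{lemPsi} at $\kappa_1$ and \eqref{good} give $\|W^{(1)}\|_2^2\ls m/L$. Hence
\[
\|W-Z\|_2^2\ls m/L,\qquad\Tr Z\ls mLs,\qquad\|Z\|_3\ls\Lambda,\qquad\iota_x^*Z\iota_x\ls Ls+|\omega_x| .
\]
Let $I$ be the coordinate projection onto the sites with $|\omega_x|>\varrho^{3/2}$. Since $Ls\le\varrho^{3/2}$, we have $\Tr(IZ)\ls\beta\Lambda\varrho^{-3/2}$. So $\tilde Z=(1-I)Z(1-I)$ satisfies
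\[
\|Z-\tilde Z\|_2^2\le2\Tr(IZ^2)\le2\big(\Tr(IZ)\Tr Z^3\big)^{1/2}\ls m\beta^{1/2}\varrho^{1/4}\le m/L .
\]
Let $z_e$ be the partial trace of $\tilde Z_{ee}$ over $\cl K$, and put $z=\bigoplus_e1\otimes z_e$. Then $0\le\tilde Z\le\sC z$. Define $P_e=\mathbf 1(z_e\ge\lambda)$ with $\lambda=1/(sL^3)$.

The first and third claims follow from $P_e\le z_e/\lambda$, since all entries of $z_e$ are $O(\varrho^{3/2})$. For the second, write $\tilde Z=z^{1/2}Z'z^{1/2}$ with $\|Z'\|\le\sC$. H\"older's inequality gives
\[
\|\tilde Z(1-P)\|_2^2\ls\|z\|_2\|z(1-P)\|_2\ls(m\lambda\Tr z)^{1/2}\ls m/L.\qedhere
\]
\end{proof}

\subsection{The bias}
We keep $P$ fixed. For $t\in[t_*,t_*+\tau]$ and $e\in\cl E_+$ put
\[
Z_e(t)=\sum P_eu_iu_j^*P_{\bar e},
\]
where the sum is over the pairs of types $e,\bar e$ accepted since $t_*$. Let $Z$ now be the symmetric operator with blocks $J_e\otimes Z_e$. With $m_*=Ns_*$ and $\mu=s_*/L$, we choose
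\[
y_e=-\gamma Z_e,\qquad\gamma=\frac{R^6N^{1/3}}{\tau^2m_*\mu}.
\]
We also stop if some $\|Z_e\|$ exceeds $\mu L^{-1/2}$. Until then $\|y_e\|\ls d/R$. As $\|u_x\|_{\ell^1}\le4$, Lemma \ref{lemP} gives $|P_eu_x|^2\le1/\Lambda$ and $|\varphi|\ls\beta L^3\varrho^{1/2}$. So the bias is admissible.

We check that this extra stop is unlikely. With probability $1-o(1)$ there are $O(\tau m)$ proposals. Each changes $Z_e$ by a matrix of norm at most $1/\Lambda$. Its conditional mean is $O((d+1/\Lambda)/m)$, and its conditional row and column variances are $O(m^{-2}\Tr P)$. By the matrix Freedman inequality \cite{Tro}, an $N\times N$ martingale with increments of norm at most $a$, and predictable row and column variations at most $a^2$, stays below $Ca\log N$ with probability $1-o(1)$. Hence
\[
\|Z_e\|\ls\sqrt\tau\,sL^2+1/\Lambda\ls\mu/L,
\]
which is well below the threshold.

\begin{proposition}\label{push}
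With probability $1-o(1)$, for all $t\in[t_*,t_*+\tau]$,
\[
\Tr_V(WZW)\ge2(t-t_*)m_*\mu\,\Xi-O(\tau m\mu L^{-1/2}).
\]
\end{proposition}

\begin{proof}
Let $p=P\iota$ and $\|b\|\le1$. On acceptance, the increment of $\Tr(bWZW)$ is its increment with $Z$ frozen, plus
\[
\cl I=\tr(Jp^*W'bW'p).
\]
By Lemma \ref{crude}, the first part has drift $O(m\mu L^{-1/2})$ and variance rate $O(\varrho m^2\mu^2/L)$.

(i) We compute $\cl I$. Put $q=\iota^*Wp$ and $\psi=\Lambda^{-1}p^*WbW\iota$. By \eqref{update}, $W'p=\Pi W(p+\iota c)$ with $c=T(q-\omega\iota^*p)-\iota^*p$. Therefore
\[
p^*W'bW'p=p^*WbWp+\Lambda(\psi c+c^*\psi^*+c^*\alpha_2c)-(q+\omega c)^*b(q+\omega c).
\]
The diagonal blocks of $\omega,q,\psi,\alpha_2$ are $O(\mathsf b_n)$, where
\[
\mathsf b_n=|\omega_n|+\big((1+r_n)/\Lambda\big)^{1/2},\qquad\E\mathsf b_n^2\ls1/\Lambda .
\]
Let $\mathsf z$ be $\mathsf b_1\mathsf b_2$ plus the norms of the off-diagonal blocks of these four matrices and of $\Lambda^{-1}p^*WbWp$. Then $1/\Lambda\le\mathsf z\ls1$ and $\xi\le\mathsf z$. By \eqref{off}, $\E\mathsf z^2\ls\Lambda^{-2}$.

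The matrix $\iota^*p$ is block diagonal and $O(1/\Lambda)$. So \eqref{T} gives
\[
c_{11},c_{22}=O(\mathsf z),\qquad c_{12}=J_eq_{22}+O(\mathsf z\mathsf b_2),\qquad c_{21}=J_e^*q_{11}+O(\mathsf z\mathsf b_1).
\]
It follows that $(c^*\alpha_2c)_{12}=O(\mathsf z^2)$, and that the off-diagonal blocks of $q+\omega c$ are $O(\mathsf z)$. Thus
\[
\cl I=\tr(Jp^*WbWp)+2\Lambda\tr(\psi_{11}J_eq_{22}J_e^*)+2\Lambda\tr(\psi_{22}J_e^*q_{11}J_e)+O(\Lambda\mathsf z^2).
\]
The right side is $O(\Lambda\mathsf z)$. So the formula also holds on rejection, with $\cl I=0$, and the variance rate of $\cl I$ is $O(m)$. The first term has mean zero under $\E$, and the next two factorize. The bias changes the drift by $O(md)$. Hence the drift of $\cl I$ is
\begin{equation}\label{driftI}
2\Tr\big(bWP(\cl J\Omega)W\big)+O(m/\Lambda),\qquad\Omega=m^{-1}\Tr_V(PWP).
\end{equation}

(ii) We bound $\Omega$ from below. Lemma \ref{crude} with the test matrix $1-P$, and Doob's inequality, show that $\|W(1-P)\|_2^2\ls m/L$ throughout the interval. For $x\ge-1$ we have
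\[
x\ge\mu x^2-\mu^2|x|^3-2\cdot\mathbf 1(x\ne0).
\]
Apply this to $PWP$, and use \eqref{Sl} and $\Psi_s=\Psi_{s_*}+O(\tau)$. We get
\[
\Omega\ge\mu\Psi_{s_*}(1)-O\big(\mu L^{-1/2}+\mu^2/s+s^2L^4\big)=\mu\big(\Psi_{s_*}(1)-O(L^{-1/2})\big).
\]
The map $\Omega\mapsto\Tr_V(WP(\cl J\Omega)W)$ preserves positivity. So we may insert this lower bound in \eqref{driftI}, and then remove $P$. The drift of $\Tr_V(WZW)$ is thus at least $2m_*\mu(\Xi-O(L^{-1/2}))$. By Doob's inequality its martingale part is $O(\sqrt m+\varrho^{1/2}m\mu L^{-1/2})$, which is $O(\tau m\mu L^{-1/2})$.
\end{proof}

\subsection{Proof of Theorem \ref{perm}}
Apply Proposition \ref{stab} on $[t_*,t_*+\tau]$. There $\cl U=1+O(\tau)$, $Y=-\gamma Z$ and $\Tr_V(WZW)\ls m\mu L^{-1/2}$. Hence $S\ls R^2\Lambda+\Lambda/(R\tau)$, and with probability $1-o(1)$ the process is not stopped. Proposition \ref{push} and \eqref{planted} give
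\[
S(t_*+\tau)\le(\sC R^5-R^6)N^{1/3}\,\Xi+O(\Lambda/R).
\]
So the positive part of $S$ is now $O(\Lambda/R)$.

We remove the negative part by adding the positive operator $\bigoplus_em_e^{-1}(S_e)_-\otimes1$ to $W$. This operator has norm $O(d)$. It changes $h_2$ by $O(md^2)$ and $h_3$ by $O(md)$. The new value of $\tr\cl D$ is $O(\tr\cl D+md^2)$. The resulting state satisfies, for $\|b\|\le1$,
\[
\|S\|+\tr\cl D\ls\Lambda/R,\qquad h_2(b)\ls\Lambda^2/R,\qquad|h_3(b)|\le\sC\Lambda^3 .
\]
We continue with $\beta=1$ and without bias. By Proposition \ref{stab} and $\eta\le R^{-1/2}$, with probability $1-o(1)$ the state is good until $s=N^{-3/5}$. Fix such an outcome.

We pair all remaining sites at once, by independent uniform bijections. Let $\mathbf J$ be the sum of $\iota J\iota^*$ over these last pairs. Its blocks are $J_e\otimes U_e$, where $U_e:V_{\bar e}\to V_e$ is induced by the bijection. Schur orthogonality for the standard representation of the symmetric group gives
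\[
\E\|W\mathbf JW\|_2^2\ls\|W\|_2^4/m\ls mv^2\le N^{-2/15}.
\]
So some choice has $\|(\mathbf JW)^2\|<1$. The first part of Lemma \ref{lemT} applies, with the same proof, to the direct sum of these pairs. Hence $M>0$ at the complete pairing, and $\pi(H)>\kappa_0=N^{-2/3+2\delta}$.\qed

\section{Covering surfaces}\label{s6}

From the previous sections we keep only Theorem \ref{perm} and the remark on Schur complements. Constants may now depend on $X$, and $O(\cdot)$ has its usual meaning. We put $a=\lceil\log^2N\rceil$ and $\nu=N^{-20}$.

\subsection{A free quotient}
Enclose the cusps in disjoint discs with two cusps each, except for one disc with three cusps if $k$ is odd. Since $X$ is not the thrice-punctured sphere, the complement is an annulus or can be cut into pairs of pants. We obtain a multicurve $\cl C_0$ whose complementary \emph{pieces} are these discs and pants.

For a disc $P$, let $\chi_P:\pi_1(P)\to\bb Z$ take the values $(1,-1)$ or $(1,1,-2)$ on the cusps. For a pair of pants let $\chi_P=0$. These maps vanish on $\partial P$. So they define a homomorphism $\phi_0$ from $\Gamma$ onto the fundamental group of a graph of groups, with vertex groups $\bb Z$ or $0$ and trivial edge groups. This group is free. We embed it in a group $\bb F$ as in Theorem \ref{perm}, by sending the generator of each vertex group to the conjugate of $\ft$ by a new letter.

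In each piece we choose disjoint arcs, called \emph{seams}:
\begin{itemize}
\item in a pair of pants, three arcs joining distinct boundary curves;
\item in a disc with two cusps, one arc separating the cusps;
\item in a disc with three cusps, three arcs, each cutting off one cusp.
\end{itemize}
Take three parallel copies of the arcs of the first two kinds. Each boundary curve then carries six endpoints, and the arcs join up to a multicurve $\cl C'$ that forms no bigons with $\cl C_0$.

Let $\mathsf T$ be the product of the left Dehn twists about the components of $\cl C'$. We transport the curves, pieces, seams and maps $\chi_P$ by $\mathsf T^a$, and put $\phi=\phi_0\circ\mathsf T_*^{-a}$. We realize $\cl C=\mathsf T^a\cl C_0$ by geodesics, and the seams by orthogeodesics. Word lengths grow at most linearly under powers of a multitwist. So $\cl C$ has length $O(a)$, and $|\phi(\gamma)|=O(a)$ for each fixed $\gamma$. The generators $\gamma_j$ of the cusp groups satisfy
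\begin{equation}\label{cusps}
\phi(\gamma_j)=w_j\ft^{k_j}w_j^{-1},\qquad|w_j|=O(a),\qquad|k_j|\in\{1,2\},
\end{equation}
and $|k_j|=2$ occurs only if $k$ is odd.

Consider the annular cover of a component of $\cl C'$. A lift of $\cl C$ crossing the core meets a lift of $\cl C_0$ crossing the core at least $a-O(1)$ times; see \cite[Section 2.4]{MM}. So it winds at least $a-O(1)$ times about the core, and crosses it at an angle $O(e^{-ca})$. The arcs of $\cl C'$ have bounded length. Hence \emph{every seam has length $O(e^{-ca})$}, and every component of $\cl C$ has length at least $ca$.

\begin{lemma}\label{return}
Let $P$ be a piece, and let $\ell$ be a boundary line of its universal cover in $\bb H$. For $z,z'\in\ell$ we have
\[
\sum_{\gamma\in\ker\chi_P,\ \gamma\ell\ne\ell}e^{-(1+\nu)\dist(z,\gamma z')/2}\le e^{-ca}.
\]
\end{lemma}

\begin{proof}
The seams cut the universal cover into a tree of tiles. A tile is either a right-angled hexagon or an infinite polygon about a cusp. Give the weight $e^{-(1+\nu)r/2}$ to a side at distance $r$. We claim:
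\begin{itemize}
\item[(a)] seen from a boundary point of a tile, the sides of that tile have total weight $O(1/\nu)$;
\item[(b)] seen from a seam, the sides of the tile that do not meet it have total weight $O(e^{-ca}/\nu)$.
\end{itemize}
For a hexagon, (b) follows from the formulas for right-angled hexagons and pentagons, since the seams are exponentially short. Normalize an infinite polygon to be invariant under $z\mapsto z+1$. Its boundary lines are then disjoint half-circles. So its boundary lies below height $1/2$, and its seams lie at height $O(e^{-ca})$. Both claims follow from $\cosh\dist(z,z')=1+|z-z'|^2/(2yy')$.

Two distinct boundary lines of one tile are never equivalent under $\ker\chi_P$. In a pair of pants they cover different boundary curves. In a disc they differ by a nonzero power of a cusp generator, while $\chi_P$ vanishes on their stabilizers.

Therefore the segment from $z$ to $\gamma z'$ crosses $n\ge1$ seams. If $n=1$, then $\gamma\ell$ does not meet that seam, and (b) applies to the last tile. If $n\ge2$, then (b) applies to the $n-1$ intermediate tiles. Each side contains a bounded number of points $\gamma z'$. So the sum is at most $C\nu^{-2}\sum_{n\ge1}(Ce^{-ca}/\nu)^n$.
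\end{proof}

\subsection{The spectral edge of the free cover}
Let $\widehat X=\ker\phi\backslash\bb H$. It is a tree of copies of the covers $\widehat P$ of the pieces defined by $\ker\chi_P$, glued along closed geodesics. By \eqref{cusps}, $\ker\phi$ has no parabolic elements, so the injectivity radius of $\widehat X$ is bounded below. The von Neumann dimension of a spectral subspace of $\Delta_{\widehat X}$ is the integral over $X$ of the diagonal of its projection kernel.

\begin{proposition}\label{free}
We have $\Delta_{\widehat X}\ge1/4-4\nu^2$. For $N^{-2}\le u\le1$, the spectral subspace of $[0,1/4+u]$ has von Neumann dimension $O(u^{3/2})$.
\end{proposition}

\begin{proof}
Let $Q^\nu(F)=\int|\nabla F|^2-(1/4-\nu^2)F^2$. On $\bb H$, the Green function of this form is
\[
G_\nu(r)=\frac1{2\pi}\int_r^\infty\frac{e^{-\nu x}\,dx}{\sqrt{2\cosh x-2\cosh r}} .
\]
It is comparable to $e^{-(1/2+\nu)r}$ for $r$ bounded below, and $|\partial_\nu G_\nu|\le C(1+r)e^{-r/2}$.

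(i) Let $\ell$ be a boundary geodesic of $\widehat P$. Let $\langle F,\cl N_\ell F\rangle$ be the least value of $Q^\nu$ on the funnel bounded by $\ell$, given the boundary values $F$. The operator $\cl N_\ell$ is a Fourier multiplier with $0\le\cl N_\ell\le C(1-\partial^2)$. By reflection, $(2\cl N_\ell)^{-1}$ is the restriction to $\ell$ of the Green function $G_\nu^{\rm cyl}$ of the cylinder with core $\ell$.

Attaching funnels to $\widehat P$ gives the surface $\ker\chi_P\backslash\bb H$. By Lemma \ref{return}, the sum of images of $G_{\nu/2}$ converges there. So $Q^\nu$ is positive definite on this surface. On $\ell$ its Green function is $(2\cl N_\ell)^{-1}+\cl R$. By the lemma and interior elliptic estimates, the kernel of $\cl R$ and its derivatives of bounded order are $O(e^{-ca})$. Hence $\|\cl N_\ell\cl R\cl N_\ell\|\le e^{-ca}$.

Extend a function $F$ on $\widehat P$ to the funnels by the minimizers. Apply the inequality $Q^\nu(F)\ge2\langle F,\rho\rangle-\langle\rho,G\rho\rangle$, where $G$ is this Green function, to the source $\rho=2\cl N_\ell F$ on $\ell$. This gives
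\[
Q^\nu_{\widehat P}(F)\ge\langle F,\cl N_\ell F\rangle-\sum_{\ell'\ne\ell}\langle F,\cl N_{\ell'}F\rangle-e^{-ca}\|F\|_{L^2(\ell)}^2 ,
\]
where $\ell'$ runs over the other boundary curves of $\widehat P$.

(ii) Fix a gluing geodesic $\ell_0$ of $\widehat X$, and let $F\in C_c^\infty(\widehat X)$. We sum the last inequality over the tree, taking for $\ell$ the boundary curve that leads to $\ell_0$. The sum telescopes. The multicurve $\cl C$ consists of $O(a)$ short segments in a fixed compact part of $X$, so the trace inequality gives $\sum_\ell\|F\|^2_{L^2(\ell)}\le Ca\|F\|_{H^1}^2$. As $e^{-ca}\ll\nu^2$, we obtain
\[
(1+e^{-ca})\,Q^{2\nu}_{\widehat X}(F)\ge2\langle F,\cl N_{\ell_0}F\rangle\ge0 .
\]
This is the first claim. By duality it also gives
\[
\iint_{\ell_0\times\ell_0}G_{3\nu}^{\widehat X}\le(1+e^{-ca})\iint_{\ell_0\times\ell_0}G_\nu^{\rm cyl}\le\iint_{\ell_0\times\ell_0}G_{3\nu}^{\rm cyl}+Ca\nu .
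\]
All images are positive, and the nontrivial images in the cylinder are at distance at least $ca$. So, for a unit segment $I$ of a lift of $\ell_0$,
\[
\sum_{\gamma\in\ker\phi\setminus1}\iint_{I\times I}G_{3\nu}(\dist(z,\gamma z'))\le Ca\nu .
\]

(iii) The function $\Theta(z)=\sum_{\gamma\in\ker\phi\setminus1}G_{3\nu}(\dist(z,\gamma z))$ is $\Gamma$-invariant, because $\ker\phi$ is normal. Outside cusp regions of area $O(N^{-3})$, every point of $X$ is within $3\log N+C$ of $I$. At such points $\Theta\le CN^6a\nu\le N^{-1}$.

At the same points, the positive operator $G^{\widehat X}_{\sqrt u}-G^{\widehat X}_{2\sqrt u}$ has diagonal at most $C\sqrt u+\Theta\le C\sqrt u$. This operator dominates $3/(10u)$ times the spectral projection of $[0,1/4+u]$. In the remaining cusp regions the projection kernel is bounded, by elliptic regularity. They contribute $O(N^{-3})=O(u^{3/2})$.
\end{proof}

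\subsection{Proof of Theorem \ref{main}}
For an orthogonal representation $\pi$ of $\bb F$, let $\Delta_\pi$ be the Laplacian on functions with $F(\gamma z)=\pi(\phi(\gamma))F(z)$. An action as in Theorem \ref{perm} defines a cover of degree $N$, whose new spectrum is that of $\Delta_\pi$. By \eqref{cusps} and the parity assumption, every $\gamma_j$ acts as an $N$-cycle. So the cover is connected and has $k$ cusps, and $\Delta_\pi$ has discrete spectrum.

\emph{Summing the cusps.} Let $X_0$ be the compact part of $X$ bounded by the horocycles of length one. In a cusp $\{y\ge1\}$, write the component of frequency $\xi$ as $e^{i\xi x}\sqrt y\,\psi(\log y)$. Its squared norm is $\int_0^\infty|\psi|^2$, and for any $\alpha\ge0$ its contribution to $Q^\alpha$ is
\begin{equation}\label{mode}
-\tfrac12|\psi(0)|^2+\int_0^\infty|\psi'|^2+(\xi^2e^{2r}+\alpha^2)|\psi|^2\,dr .
\end{equation}
Let $f_\alpha(\xi)$ be the infimum of the integral subject to $\psi(0)=1$. In terms of Bessel functions, $f_0(\xi)=|\xi|K_1(|\xi|)/K_0(|\xi|)$. Multiplying the minimizer for $\alpha=0$ by $e^{-\alpha r}$ shows that $f_\alpha\le f_0+\alpha$. Thus minimizing $Q^0$ over the cusps leaves the form
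\[
q_\pi(F)=\int_{X_0}\big(|\nabla F|^2-\tfrac14|F|^2\big)+\big\langle F,(f_0(-i\partial_x)-\tfrac12)F\big\rangle_{\partial X_0}.
\]
It is bounded on $H^1(X_0)$, uniformly in $\pi$.

As $\xi\to0$ we have $f_0(\xi)\sim1/\log(1/|\xi|)$ and $f_0'(\xi)=O(1/|\xi|)$. So $f_0$ agrees on $[-1,1]$ with a cusp function $f$. Take an even real Schwartz function $\rho$ whose Fourier transform $\hat\rho$ is supported in $(-1,1)$ and equals $1$ near $0$. Split
\[
f_0=(1-\hat\rho^2)f_0+\hat\rho^2f .
\]
The first term is a smooth symbol, so its kernel decays rapidly. At the $j$th cusp, the second term contributes exactly
\[
\big\langle v_j,f(\pi(\ft)^{|k_j|})v_j\big\rangle,\qquad v_j=\pi(w_j)^{-1}\int_{\bb R}\rho(x)F(x+i)\,dx .
\]

\emph{Discretization.} Fix a smooth triangulation of $X_0$, and subdivide it to mesh $h=N^{-\varepsilon_1}$, with $\varepsilon_1$ a small multiple of $\varepsilon_0$. Restrict $q_\pi$ to continuous piecewise polynomials of a fixed degree $p\ge2/\varepsilon_1$. Let $|F|$ now denote the $\ell^2$ norm of the nodal values. Then $\|F\|_{L^2}+\|F\|_{L^2(\partial X_0)}\le C|F|\le Ch^{-1}\|F\|_{L^2}$.

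Truncate the sums over translates along the horocycles at distance $1/h$. By rapid decay, this changes the form by at most $N^{-2}|F|^2$. Then add $N^{-1}|F|^2$. The result is the form of $\pi(A_0)$, where
\[
A_0=A_1+\sum_jv_j^*f(\ft^{|k_j|})v_j .
\]
Here $A_1$ and the truncated $v_j$ are matrices over $\bb R[\bb F]$. Their sizes, supports, word lengths and norms are at most $h^{-C}$, with $C$ independent of $\varepsilon_1$.

We verify \eqref{edge} in the regular representation of $\phi(\Gamma)$, after undoing the conjugations by $w_j$; this gives the same spectral measure. Let $F$ lie in the spectral subspace where $A_0\le u$. Extend it to the cusps by the minimizers for $\alpha=N^{-2}$. The extension is injective and equivariant, and satisfies
\[
Q^\alpha_{\widehat X}(F)\le\Big(u-\frac1{2N}\Big)|F|^2 .
\]
By Proposition \ref{free}, the subspace is trivial if $u<1/(2N)$. Otherwise the extensions have Rayleigh quotient at most $1/4+Ch^{-2}u$. Proposition \ref{free} and min--max give $\mu_{A_0}((-\infty,u])\le h^{-C}u^{3/2}$. When $Ch^{-2}u>1$ this bound is trivial.

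Finally, fix $\bar f>\max f$. We have
\[
\langle v,fv\rangle=\bar f|v|^2+\min_{v'}\big(2\langle v',v\rangle+\langle v',(\bar f-f)^{-1}v'\rangle\big),
\]
and $(\bar f-f)^{-1}-\bar f^{-1}$ is again a cusp function. Adding one variable for each cusp, we exhibit $A_0$ as a Schur complement of a matrix $A$ that satisfies the assumptions of Theorem \ref{perm} with $D=N^{\varepsilon_0}$. We obtain an action of $\bb F$ for which
\begin{equation}\label{final}
q_\pi(F)\ge\tfrac12N^{-2/3+2\delta}|F|^2
\end{equation}
for all piecewise polynomials $F$ as above.

\emph{Conclusion.} Suppose that $\Delta_\pi$ has a normalized eigenfunction $F$ with eigenvalue at most $1/4+u$, where $u=N^{-2/3+\delta}$. Then $q_\pi(F)\le Q^0(F)\le u$. All frequencies in the cusps satisfy $|\xi|\ge2\pi/N$, so the integral in \eqref{mode} is at least $c(\log N)^{-2}\int|\psi|^2$. With the trace inequality on $X_0$, this gives
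\[
u\ge c(\log N)^{-2}\|F\|_{L^2(X\setminus X_0)}^2-C\|F\|_{L^2(X_0)}^2 .
\]
Hence $\|F\|^2_{L^2(X_0)}\ge c(\log N)^{-2}$.

By elliptic regularity $\|F\|_{H^{p+1}(X_0)}\le C$, uniformly in $\pi$. So the nodal interpolant $F_h$ is within $O(h^p)=O(N^{-2})$ of $F$ in $H^1(X_0)$. Applying \eqref{final} to $F_h$, we get
\[
c(\log N)^{-2}N^{-2/3+2\delta}\le q_\pi(F_h)\le2N^{-2/3+\delta}.
\]
This is false for large $N$, and Theorem \ref{main} follows.\qed

\end{document}
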